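\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Gr}{Gr}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\G}{\mathcal{G}}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}
\title{Vassiliev Invariants and Graph Homology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The number of independent Vassiliev invariants of order $n$ is eventually
smaller than $n!/c^n$ for every constant $c$: it is at most
$n!/(\log n)^{(5/4-o(1))n}$. The proof reduces Jacobi diagrams to forests
attached to ``bonnets'', similar to those of Cooper. Cutting 3-manifolds
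along spheres gives a similar bound for commutative graph homology in all
degrees close to the top one.
\end{abstract}

\maketitle

\section{Introduction}

The knot invariants of order at most $n$, in the sense of Vassiliev, form a
finite dimensional vector space $V_n$. How quickly its dimension grows is one
of the oldest problems in the subject, see \cite{CDM}. Chmutov and Duzhin
\cite{CD} bounded the dimension of $V_n/V_{n-1}$ by $(n-1)!$, and Ng \cite{Ng}
by $(n-2)!/2$. An exponential factor was gained by Stoimenow \cite{Sto} and
enlarged by Bollob\'as and Riordan \cite{BR}. The best upper bound known to us
is Zagier's \cite{Zag},
$$\dim V_n/V_{n-1} = O\big(n!\,\sqrt{n}\,(6/\pi^2)^n\big).$$
In the other direction, Dasbach \cite{Das} found $\exp(c\sqrt n)$ independent
primitive invariants.

These bounds do not decide whether the growth is factorial, that is, whether
$\dim V_n\geq n!/c^n$ for some $c$ and infinitely many $n$. There is a reason
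to take this possibility seriously. The diagrams which index Vassiliev
invariants form the top degree of a commutative graph complex, and Borinsky
\cite{Bor} has shown that the total homology of Kontsevich's commutative graph
complex \cite{Kon} does grow factorially.

Cooper \cite{Coo}, adapting work of Costello \cite{Cos}, studies graph
complexes for connected sums of $S^1\times S^2$ with sphere and torus
boundary. There a torus appears as a loop with legs, called a \emph{bonnet}.
The rest of a graph is absorbed by gluing along spheres, the result is
filtered by the size of the bonnet, and the operad relations leave a small
complex at each bonnet. For the commutative operad this is the Harrison
complex.

We make a similar reduction for the Lie operad, where what is left at a bonnet
is a symmetric power. Our graphs have no boundary tori, so we choose the
bonnets ourselves, and we take as many as the graph can hold. The remainder is
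then a forest, and each leg of the forest only needs to remember the bonnet on
which it ends. This rules out factorial growth.

\begin{theorem}\label{main}
Let $a<5/4$. For all sufficiently large $n$, and for invariants with values in
any field,
$$\dim V_n \leq \frac{n!}{(\log n)^{an}}.$$
In particular, $(\dim V_n/n!)^{1/n}\to 0$.
\end{theorem}

Below the top degree, bonnets have to be replaced by the mapping class groups
of the pieces into which a sphere system cuts $\#^gS^1\times S^2$. Write
$\G^+(g)$ and $\G^-(g)$ for the even and odd commutative graph complexes of
loop order $g$. They are graded by the number of edges, so that trivalent
graphs have degree $3g-3$.

\begin{theorem}\label{mainB}
There is a constant $C$ such that, for all $g\geq 2$ and $\delta\geq 0$,
$$\dim H_{3g-3-\delta}(\G^{\pm}(g)) \leq C^g\Big(\delta+\frac{g}{\log g}\Big)^{g}.$$
\end{theorem}

It follows that, in large even genus, almost all of the top weight cohomology
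of the moduli space of curves lies a linear distance above the middle degree,
see corollary \ref{curves}. We do not determine the true growth rate of
$\dim V_n$. The gap between theorem \ref{main} and the known lower bounds is
still large.

Several ingredients are borrowed. That the legs of a loop commute up to
shorter loops is the diagrammatic Poincar\'e--Birkhoff--Witt argument of
\cite{BN}. Comparing a maximal family of disjoint cycles with the number of
loops goes back to Erd\H{o}s and P\'osa \cite{EP}. Commutative graph homology
is related to graphs labelled by the homology of the groups $\Gamma_{g,s}$ in
Ward's work \cite{War} on the Feynman transform \cite{GK}, and section
\ref{spheres} gives a variant of this relation. For another use of sphere
complexes in this spirit, see \cite{BMP}.

\section{Graphs and Diagrams}

In this section we fix conventions, prove two lemmas about graphs and recall
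the passage from knots to diagrams. The letter $C$ denotes an absolute
constant which may change from line to line.

\subsection{Graphs}

Graphs are finite and may have loops and multiple edges. A \emph{cycle} is an
embedded circle, and its \emph{length} is its number of edges. The first Betti
number of $X$ is written $b(X)$.

\begin{definition}{(pinned graph)}
A \emph{pinned graph} is a graph together with a set of \emph{special}
vertices which meets every cycle.
\end{definition}

\begin{lemma}\label{count}
Let $m\geq 1$. Consider pinned graphs $X$ with $b(X)=b$, at most $m$ special
vertices, and at most $r$ vertices and edges altogether, each vertex and edge
having one of two colors. There are at most $C^r m^b$ of these up to
isomorphism.
\end{lemma}

\begin{proof}
The edges with no special endpoint form a forest. Extend it to a spanning
forest of $X$. Each of the $b$ remaining edges has an end at a special vertex.
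Detach one such end from each of them, making it a new leaf. The result is a
forest with at most $r$ vertices, on which we record the colors, the special
vertices and the new leaves. Plane forests are counted by Catalan numbers, so
there are at most $C^r$ possibilities. To recover $X$ it is enough to choose a
special vertex for each of the $b$ new leaves.
\end{proof}

The next lemma is a form of the Moore bound.

\begin{lemma}\label{moore}
Let $D\geq 2$ be an integer. If a graph $Y$ with $k\geq 1$ vertices does not
contain $k+1$ edge-disjoint cycles, then it has at most $k(D+2+2\log_D k)$
edges.
\end{lemma}

\begin{proof}
Set $r=\lfloor\log_D k\rfloor+1$. We claim that a graph with $k$ vertices and
more than $Dk$ edges has a cycle of length at most $2r$. Deleting vertices of
valence at most $D$, one at a time, removes at most $Dk$ edges. This leaves a
non-empty subgraph in which every valence exceeds $D$. At any vertex of this
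subgraph there start at least $D^r>k$ paths of length $r$ without
backtracking. Two of them have the same endpoint, and their union contains the
required cycle.

If $Y$ had more than $Dk+2rk$ edges, then we could remove such a cycle $k+1$
times in succession.
\end{proof}

\subsection{Jacobi Diagrams}

Fix a field $\K$. A \emph{Jacobi graph} of degree $n$ is a graph with $2n$
vertices, each of valence 1 or 3, with a cyclic order of the half edges at
each trivalent vertex. The univalent vertices are not labelled.

The AS relation says that reversing a cyclic order changes the sign. For the
IHX relation, take an edge joining two distinct trivalent vertices, and let
$x,y,p,q$ be the four other half edges at these vertices. Write $[xp|yq]$ for
the graph in which $x,p$ lie at one end of the edge and $y,q$ lie at the
other. The relation has the form
\begin{equation}\label{ihx}
\pm[xp|yq]\pm[xq|yp]\pm[xy|pq]=0.
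\end{equation}
The signs will play no role. Note that the three graphs are homotopy
equivalent.

\begin{definition}{($J_n$)}
The vector space $J_n$ is spanned over $\K$ by the Jacobi graphs $G$ of degree
$n$ with $b(G)\leq n+1$, modulo AS and IHX.
\end{definition}

A connected Jacobi graph of degree $n$ with $u$ univalent vertices has
$b=n+1-u$. So the condition on $b(G)$ holds when $G$ is connected, and also
when every component of $G$ has a univalent vertex.

\begin{lemma}\label{knots}
For $\K$-valued invariants and $n\geq 1$, we have
$\dim V_n/V_{n-1}\leq\dim J_n$.
\end{lemma}

\begin{proof}
The space $V_n/V_{n-1}$ embeds in the dual of the space $\mathcal{A}_n$ of
chord diagrams modulo the four term relation. By \cite[Theorem 6]{BN}, whose
proof involves no division, $\mathcal{A}_n$ is also spanned by Jacobi graphs
attached to a circle along their univalent vertices, with every component
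meeting the circle. The relations AS, IHX and STU hold among these.

Filter $\mathcal{A}_n$ by the number of vertices on the circle. By STU,
exchanging two neighbors on the circle changes a diagram by one with fewer
such vertices. The associated graded space is therefore a quotient of the
summand of $J_n$ spanned by graphs with a univalent vertex in every component.
\end{proof}

\section{Bonnets}

In this section we construct a small spanning set for $J_n$ and deduce theorem
\ref{main}.

\subsection{Packings and Shapes}

A \emph{packing} of a Jacobi graph $G$ is a set of pairwise disjoint cycles,
possibly empty. The cycles of a packing are called \emph{bonnets}. At each
vertex of a bonnet there is one half edge not belonging to the bonnet, which
we call a \emph{leg}. A packing has \emph{type} $(k,\ell)$ when it consists of
$k$ bonnets of total length $\ell$.

\begin{definition}{(shape)}
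The \emph{shape} of a packed graph $G$ is the graph $X$ obtained by collapsing
each bonnet to a special vertex and forgetting all cyclic orders. A shape with
$k$ special vertices is \emph{saturated} when no packed graph of that shape
contains $k+1$ disjoint cycles.
\end{definition}

Up to AS, a packed graph is recovered from its shape by choosing a cyclic
order of the half edges at each special vertex. The shape determines the type,
and $b(X)=b(G)-k$.

\begin{theorem}\label{generate}
The dimension of $J_n$ is at most the number of isomorphism classes of
saturated shapes of Jacobi graphs $G$ of degree $n$ with $b(G)\leq n+1$.
\end{theorem}

\begin{proof}
Say that the type $(k',\ell')$ is \emph{earlier} than $(k,\ell)$ when $k'>k$,
or when $k'=k$ and $\ell'<\ell$. Let $\mathcal{F}_{k,\ell}\subset J_n$ be
spanned by the graphs having a packing of type $(k,\ell)$ or earlier. This is
a finite filtration, and it exhausts $J_n$ because the empty packing is
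allowed. The graded piece $\Gr_{k,\ell}$ is spanned by the packed graphs of
type $(k,\ell)$.

Take an edge joining two distinct vertices of a bonnet and belonging to that
bonnet. Let $p,q$ be the legs at its ends, and let $x,y$ be the adjacent half
edges of the bonnet, so that the graph is $[xp|yq]$. The graph $[xq|yp]$
inherits a packing of the same shape, in which the two legs have been
exchanged. In $[xy|pq]$ the bonnet passes through only one end of the edge,
and the other bonnets are untouched. This graph has a packing of type
$(k,\ell-1)$, so it vanishes in $\Gr_{k,\ell}$.

By (\ref{ihx}), exchanging neighboring legs changes the class in
$\Gr_{k,\ell}$ by at most a sign. Any two cyclic orders are related by such
exchanges, so packed graphs of the same shape have the same class up to sign.
If the shape is not saturated, then one of these graphs has a packing with
$k+1$ bonnets, and the common class is zero.
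\end{proof}

\subsection{Saturated Shapes}

A saturated shape is a pinned graph, since a cycle missing the special
vertices could be added to the packing. Saturation says more than this,
because the legs may be rearranged before we look for new cycles.

\begin{lemma}\label{repack}
Suppose that $G$ has a packing with $k\geq 1$ bonnets whose shape $X$ is
saturated. Then for every integer $D\geq 2$,
$$b(G)\leq k\,(2D+5+4\log_D k).$$
\end{lemma}

\begin{proof}
Remove the special vertices from the topological space $X$. Each component $T$
of what remains is a tree with valences at most 3. Let $m_T$ be the number of
its open ends, which are the half edges of $T$ at special vertices. Detaching
all but one of the ends of every $T$ turns $X$ into a forest, so
$$b(X)\leq\sum_{T:\,m_T\geq 1}(m_T-1)\leq 2\sum_T\lfloor m_T/2\rfloor.$$

Choose $2\lfloor m_T/2\rfloor$ ends of $T$. They bound a 1-chain modulo 2 in
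$T$. This chain has even valence at every vertex of $T$, hence valence 0 or 2,
and so it consists of $\lfloor m_T/2\rfloor$ disjoint arcs. Let $Y$ be the
graph whose vertices are the special vertices of $X$ and whose edges are all
of these arcs. It has $k$ vertices and at least $b(X)/2$ edges.

Suppose that $Y$ contains $k+1$ edge-disjoint cycles. Each of them which
passes through a special vertex $v$ uses a pair of half edges at $v$, and
these pairs are disjoint. Choose a cyclic order at $v$ in which the two
members of every pair are neighbors, and expand $v$ into a bonnet accordingly.
Each cycle can now cross this bonnet along the edge joining its two legs.
Doing this at every $v$ produces $k+1$ disjoint cycles in a packed graph of
shape $X$, contrary to saturation.

Lemma \ref{moore} therefore gives $b(X)\leq 2k(D+2+2\log_Dk)$. Adding $k$
gives the bound for $b(G)$.
\end{proof}

\subsection{The Number of Invariants}

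\begin{theorem}\label{jacobi}
For every $a<5/4$ and all sufficiently large $n$, we have
$\dim J_n\leq n!/(\log n)^{an}$ over every field.
\end{theorem}

\begin{proof}
We count the shapes in theorem \ref{generate}. Each has at most $5n$ vertices
and edges. By lemma \ref{count}, at most $C^n$ of them have $k=0$, and at most
$C^nk^{g-k}$ of them have given values of $k\geq 1$ and $g=b(G)$. Here
$k\leq g\leq n+1$.

Fix $\eta>0$ and set
$$\lambda=(4+\eta)\frac{\log n}{\log\log n}\quad\text{and}\quad k_0=\frac{n}{\lambda}.$$
Apply lemma \ref{repack} with $D=\lfloor\log n/(\log\log n)^2\rfloor$. Since
$D=o(\lambda)$ and $\log D\sim\log\log n$, we find that $g\leq\lambda k$ once
$n$ is large.

If $k\leq k_0$, then $g-k\leq(\lambda-1)k\leq n-k_0$, and so
$k^{g-k}\leq k_0^{n-k_0}$. For $t\geq k_0$, the derivative of $(n-t)\log t$ is
at most $\lambda-\log k_0$, which is negative for large $n$. So if
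$k\geq k_0$, then
$$k^{g-k}\leq k\cdot k^{n-k}\leq(n+1)\,k_0^{n-k_0}.$$
Summing over $k$ and $g$ gives $\dim J_n\leq C^nk_0^{n-k_0}$. Finally,
$$(n-k_0)\log k_0=n\log n-\Big(1+\frac{1}{4+\eta}+o(1)\Big)\,n\log\log n.$$
We have $\log n!=n\log n+O(n)$, and $\eta$ is arbitrary, so the theorem
follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{main}]
Lemma \ref{knots} gives $\dim V_n\leq 1+\sum_{j=1}^n\dim J_j$. Apply theorem
\ref{jacobi} with an exponent strictly between $a$ and $5/4$, and note that
the resulting bound is eventually increasing in $j$.
\end{proof}

\section{Sphere Systems}\label{spheres}

The argument above only produces a spanning set, and this does not suffice
below the top degree. In this section we replace it by a filtration of a
resolution of the graph complex. From now on coefficients are rational and
$g\geq 2$.

\subsection{Cutting Along Spheres}

Let $M_{h,s}$ be the connected sum of $h$ copies of $S^1\times S^2$ with $s$
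open balls removed. We call $h$ its \emph{genus}. Let $\Gamma_{h,s}$ be its
mapping class group, fixing the boundary, modulo twists along spheres. Thus
$\Gamma_{h,0}=\Out(F_h)$, and $\Gamma_{0,s}$ is trivial.

A \emph{sphere system} is a finite set of distinct isotopy classes of disjoint
2-spheres, none of which bounds a ball or is parallel to the boundary. We
allow the empty system. The systems in $M$ span the augmented chain complex
$\mathcal{S}(M)$ of the sphere complex. We grade it by the number of spheres,
and the differential deletes a sphere.

A system $\sigma$ in $M_{g,0}$ has a dual graph. Its edges are the spheres,
and its vertices $v$ are the pieces $M_v\cong M_{g_v,s_v}$, labelled by their
genera. A piece of genus zero has $s_v\geq 3$. We write $P(\sigma)$ for the
set of pieces of positive genus, and $\Aut(\sigma)$ for the automorphism group
of the labelled dual graph.

The following facts are standard. For (1) and (2) see \cite{Hat,RW}, and for
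(3) and (4) see \cite{BF}, \cite[\S5]{GL} and \cite[Proposition 1.2]{CHKV}.

\begin{theorem}\label{facts}
\begin{enumerate}
\item If $h\geq 1$, then $\mathcal{S}(M_{h,s})$ is acyclic. If $s\geq 3$, then
  the systems in $M_{0,s}$ correspond to trees with $s$ labelled leaves, and
  the homology of $\mathcal{S}(M_{0,s})$ lies in the top degree $s-3$, which
  is spanned by the trivalent trees.
\item The systems containing $\tau$ correspond to choices of a system in each
  piece of $\tau$.
\item The $\Out(F_g)$-orbits of systems in $M_{g,0}$ correspond to isomorphism
  classes of labelled dual graphs, and there is an exact sequence
  $$1\to\prod_v\Gamma_{g_v,s_v}\to\Stab(\tau)\to\Aut(\tau)\to 1.$$
\item The map $\Gamma_{h,s}\to\Out(F_h)$ is onto. Its kernel consists of the
  slides of the boundary spheres around loops. It is $F_h^s$ when $h\geq 2$,
  and $\Z^s/\Z$ when $h=1$ and $s\geq 1$.
\end{enumerate}
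\end{theorem}

\begin{definition}{($\G^\pm(g)$)}
Let $K$ be the quotient of $\mathcal{S}(M_{g,0})$ by the span of the systems
with $P(\sigma)\neq\emptyset$. Let $\Q^+$ be the trivial representation of
$\Out(F_g)$, and let $\Q^-=\det H_1(F_g;\Q)$. Set
$$\G^\pm(g)=(K\otimes\Q^\pm)_{\Out(F_g)}.$$
\end{definition}

This complex is spanned by the connected graphs with first Betti number $g$
and valences at least 3. They are oriented by $\det E$ in the even case and by
$\det E\otimes\det H_1$ in the odd case, and the differential contracts the
edges which are not loops. These are Kontsevich's complexes, see \cite{CoV}.
The systems spanning $K$ have finite stabilizers, so $\G^\pm(g)$ computes the
homology of $\Out(F_g)$ with coefficients in the complex $K\otimes\Q^\pm$.

\subsection{Marking the Pieces}

\begin{definition}{($L_\tau$, $d(\tau)$)}
A system $\tau$ in $M_{g,0}$ is \emph{admissible} when every sphere of $\tau$
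is adjacent to a piece of positive genus. The empty system is admissible, and
$P(\tau)\neq\emptyset$ for every admissible $\tau$. For such a system, set
\begin{align*}
L_\tau&=\det(\tau)\otimes\det(P(\tau))\otimes
\bigotimes_{u\notin P(\tau)}H_{s_u-3}(\mathcal{S}(M_u)),\\
d(\tau)&=|\tau|+|P(\tau)|+\sum_{u\notin P(\tau)}(s_u-3).
\end{align*}
The group $\Stab(\tau)$ acts on $L_\tau$ through $\Aut(\tau)$.
\end{definition}

\begin{theorem}\label{resolve}
With $\tau$ running over the orbits of admissible systems,
$$\dim H_e(\G^\pm(g))\leq\sum_\tau\dim H_{e-d(\tau)}(\Stab(\tau);L_\tau\otimes\Q^\pm).$$
\end{theorem}

\begin{proof}
Let $R$ be spanned by the pairs $(\sigma,U)$, where $\sigma$ is a system and
$U\subset P(\sigma)$ is a set of \emph{marked} pieces. Such a pair has degree
$|\sigma|+|U|$ and is oriented by $\det(\sigma)\otimes\det(U)$. There are two
differentials. The first removes an element of $U$. The second deletes a
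sphere and pushes $U$ forward to the new set of pieces, giving zero if two
marked pieces merge.

For fixed $\sigma$, the first differential defines the augmented chain complex
of the simplex on the set $P(\sigma)$. This complex is functorial for maps of
sets, so $R$ is a double complex. It is acyclic when $P(\sigma)\neq\emptyset$.
Hence the projection $R\to K$ is an equivariant quasi-isomorphism.

Define the weight of a pair by
$$w(\sigma,U)=\sum_{v\in U}(3g_v+s_v).$$
Deleting a sphere which is a loop at a marked piece raises $w$ by 1. Deleting
a sphere between a marked piece and an unmarked piece $u$ raises $w$ by
$3g_u+s_u-2\geq 1$. So every term of the differential either lowers $|U|$, or
preserves $|U|$ and raises $w$, or deletes a sphere adjacent to no marked
piece. Filter $R$ first by $|U|$ and then by $-w$. This is a finite
equivariant filtration, and only terms of the last kind survive in the
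associated graded complex.

Given $(\sigma,U)$, let $\tau\subset\sigma$ consist of the spheres adjacent to
marked pieces. The surviving differential does not change $(\tau,U)$. By
theorem \ref{facts}(2), the associated graded complex is the direct sum, over
the pairs $(\tau,U)$ in which every sphere is adjacent to a marked piece, of
the complexes
$$\det(\tau)\otimes\det(U)\otimes\bigotimes_{u\notin U}\mathcal{S}(M_u),$$
shifted by $|\tau|+|U|$. By theorem \ref{facts}(1), such a summand is acyclic
unless $U=P(\tau)$. In that case $\tau$ is admissible, and the homology is
$L_\tau$ in degree $d(\tau)$. The inequality now follows from the spectral
sequence of the filtration and Shapiro's lemma.
\end{proof}

\section{Graph Homology Near the Top Degree}

In this section we estimate the terms in theorem \ref{resolve}. A piece of
genus one is a bonnet. A piece of genus $h$ behaves like at most $3h+1$
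bonnets, and it lowers the largest possible degree by $h-1$.

\subsection{Stabilizers}

A \emph{forested graph} of rank $h\geq 2$ is a pair $(G,F)$, where $G$ is a
connected graph with $b(G)=h$ and valences at least 3, and $F\subset G$ is a
forest containing all of the vertices. The group $\Out(F_h)$ acts on the spine
of Outer space, which is a contractible cube complex of dimension $2h-3$. The
orbits of cubes correspond to the forested graphs of rank $h$, and the
stabilizer of a cube is $\Aut(G,F)$, see \cite{CuV,HV}. For $h=1$ we take the
spine to be a point. It corresponds to a circle with one edge, whose
automorphism group is $\Z/2=\Out(F_1)$.

A forested graph of rank $h$ has at most $3h$ edges and $2h$ vertices. By
lemma \ref{count}, with all vertices special, there are at most $(Ch)^h$ of
them.

\begin{definition}{(decoration)}
A \emph{decoration} of an admissible system $\tau$ consists of:
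\begin{enumerate}
\item a forested graph $(G_v,F_v)$ of rank $g_v$ for each $v\in P(\tau)$,
\item a function from the half edges at $v$ to $E(G_v)\sqcup\{0\}$, for each
  $v\in P(\tau)$, and
\item a trivalent tree whose leaves are the half edges at $u$, for each
  $u\notin P(\tau)$.
\end{enumerate}
An isomorphism of decorations may act on the dual graph by any element of
$\Aut(\tau)$.
\end{definition}

\begin{lemma}\label{stab}
The groups $H_j(\Stab(\tau);L_\tau\otimes\Q^\pm)$ vanish for
$j>\sum_{v\in P(\tau)}(2g_v-3+s_v)$. Their total dimension is at most the
number of isomorphism classes of decorations of $\tau$.
\end{lemma}

\begin{proof}
Let $N\subset\Stab(\tau)$ be the product of the kernels in theorem
\ref{facts}(4). It is a normal subgroup. It acts trivially on $L_\tau$, and
also on $\Q^\pm$ because slides act unipotently on $H_1(F_g)$. Its homology is
an equivariant quotient of
$$W=\bigotimes_{v\in P(\tau)}\ \bigotimes_{\text{half edges at }v}
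\big(\Q\oplus H_1(M_v;\Q)\big).$$

The group $\Stab(\tau)/N$ is an extension of $\Aut(\tau)$ by
$\prod_v\Out(\pi_1M_v)$. It acts on the product of the corresponding spines.
The orbits of cubes are the isomorphism classes of choices (1), and the
stabilizer $A$ of a cube is the finite automorphism group of such a choice.
The Hochschild--Serre spectral sequence, followed by the cellular chain
complex of this product, bounds our homology by
$$\bigoplus_{\text{orbits of cubes}}
\big(H_*(N)\otimes L_\tau\otimes\Q^\pm\otimes\mathrm{or}\big)_A,$$
where $\mathrm{or}$ is the orientation character of the cube.

A piece with $g_v\geq 2$ contributes at most $2g_v-3$ to the dimension of the
cube and at most $s_v$ to the degree in $H_*(N)$. A piece with $g_v=1$
contributes at most $0$ and $s_v-1$ respectively. This proves the vanishing
statement.

The space $H_1(M_v;\Q)=H_1(G_v;\Q)$ embeds in the cellular 1-chains of $G_v$.
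The space $H_{s_u-3}(\mathcal{S}(M_u))$ embeds in the span of the trivalent
trees. Both embeddings are compatible with $A$. So the module in parentheses
is a subquotient of an $A$-module which has a basis indexed by the choices (2)
and (3), permuted by $A$ up to sign. As $A$ is finite, the dimension of the
coinvariants is at most the number of orbits on this basis.
\end{proof}

\subsection{Counting Decorations}

For an admissible system $\tau$, write
$$k=|P(\tau)|\quad\text{and}\quad\gamma=\sum_vg_v.$$
Then $1\leq k\leq\gamma\leq g$, and the dual graph has first Betti number
$g-\gamma$.

\begin{lemma}\label{decor}
There are at most $C^g\gamma^{g-k}$ isomorphism classes of decorated
admissible systems with given values of $k$ and $\gamma$.
\end{lemma}

\begin{proof}
For each $h$, fix a list of representatives of the forested graphs of rank
$h$, and number the edges of each by distinct elements of $\{1,\ldots,3h\}$.
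Given a decorated system, identify each $(G_v,F_v)$ with a member of the list.
Every half edge at $v$ then receives a number between $0$ and $3g_v$.

Now alter the dual graph. Replace each $u\notin P(\tau)$ by its trivalent
tree. Replace each $v\in P(\tau)$ by a path of special vertices numbered
$0,\ldots,3g_v$, and attach each half edge at $v$ to the vertex bearing its
number. Use colors to record the edges and the initial vertices of these
paths.

No edge of $\tau$ joins two pieces of genus zero, so the result is a pinned
graph. It is connected, with first Betti number $g-\gamma$, at most $6g$ edges
and $3\gamma+k\leq 4\gamma$ special vertices. By lemma \ref{count}, there are
at most $C^g\gamma^{g-\gamma}$ such graphs.

The decorated system is determined by this colored graph together with one
member of the appropriate list for each path. Since $g_v\leq 2^{g_v}$, the
number of choices from the lists is at most
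$$\prod_{v\in P(\tau)}(Cg_v)^{g_v}\leq C^g\prod_{v\in P(\tau)}g_v^{g_v-1}
\leq C^g\gamma^{\gamma-k}.$$
Multiplying the two bounds proves the lemma.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainB}]
Let $e=3g-3-\delta$, and suppose that $\tau$ contributes to the sum in theorem
\ref{resolve}. Its dual graph has $|\tau|-(g-\gamma)+1$ vertices, and
$\sum_vs_v=2|\tau|$. By lemma \ref{stab},
$$e\leq|\tau|+k+\sum_{\text{all }v}(2g_v-3+s_v)=3g-3-(\gamma-k).$$
Hence $\gamma\leq k+\delta$. Lemmas \ref{stab} and \ref{decor} now give
$$\dim H_e(\G^\pm(g))\leq C^g\max_{1\leq k\leq g}(k+\delta)^{g-k}.$$

Set $x=\delta+g/\log g$. If $k\leq x$, then $(k+\delta)^{g-k}\leq(2x)^g$. If
$k>x$, write $k=yg/\log g$ with $y>1$. Then $k\geq\sqrt g$, so that
$k^k\geq\exp(yg/2)$ and
$$(k+\delta)^{g-k}\leq 2^gk^{g-k}
\leq\Big(\frac{2g}{\log g}\Big)^g\big(y\exp(-y/2)\big)^g\leq(2x)^g.\qedhere$$
\end{proof}

\subsection{Moduli of Curves}

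Let $w_i(g)$ be the dimension of the top weight cohomology
$\Gr^W_{6g-6}H^i(\mathcal{M}_g;\Q)$. Chan, Galatius and Payne
\cite{CGP1,CGP2} proved that
$$w_i(g)=\dim H_{6g-6-i}(\G^+(g)),$$
and that this homology is the same whether or not loops are allowed.
Borinsky's asymptotic formula \cite{Bor} shows that the Euler characteristic
$\chi_g$ of $\G^+(g)$ satisfies $|\chi_g|^{1/g}\sim g/(2\pi\mathrm{e})$ as
$g\to\infty$ through even values.

\begin{corollary}\label{curves}
There is a constant $c>0$ such that, for all sufficiently large even $g$,
$$\sum_{i\leq(3+c)g}w_i(g)\leq 2^{-g}\sum_iw_i(g).$$
\end{corollary}

\begin{proof}
The degree $i$ corresponds to $\delta=i-(3g-3)$, and $w_i(g)=0$ when
$\delta<0$. Let $C$ be the constant in theorem \ref{mainB}, and take
$c=1/(80C)$. For large $g$, every term on the left has
$\delta+g/\log g\leq 2cg$, and so is at most $(g/40)^g$. There are $O(g)$
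terms. On the other hand, $2\pi\mathrm{e}<18$, so that
$\sum_iw_i(g)\geq|\chi_g|\geq(g/18)^g$ for large even $g$.
\end{proof}

\end{document}
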